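\documentclass[11pt,oneside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark-question}[theorem]{Remark-Question}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\frg{{\mathfrak g}}
\newcommand\frh{{\mathfrak h}}
\newcommand\frk{{\mathfrak k}}
\newcommand\frl{{\mathfrak l}}
\newcommand\frp{{\mathfrak p}}
\newcommand\frs{{\mathfrak s}}
\newcommand\db{{\bar\partial}}
\newcommand\SL{{\mathrm{SL}(2,\C)}}
\newcommand\im{\operatorname{im}}
\newcommand\tr{\operatorname{tr}}
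\newcommand\Ad{\operatorname{Ad}}
\newcommand\wt{\widetilde}

\begin{document}

\title{On deformation limits of compact complex parallelizable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we study deformations in the large of compact complex parallelizable manifolds $X=\Gamma\backslash G$. We prove that, if $X$ has no non-zero closed holomorphic $1$-form, then every deformation limit of $X$ is biholomorphic to $X$. As a consequence, a compact complex parallelizable manifold is rigid in the large if and only if its first Betti number is zero. For $G=\SL$ we show that the threefolds constructed by Ghys form a class which is closed under limits, and that no other manifold occurs in an irreducible family containing $\Gamma\backslash G$. The main tool is a cohomological obstruction that $G$ inherits from its simple quotients. We also give an example showing that a limit of parallelizable manifolds need not be parallelizable in general.
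\end{abstract}

\maketitle

\setcounter{tocdepth}{2} \tableofcontents

\section{Introduction}

\noindent
Kuranishi's theorem describes the complex structures close to a given one on a compact manifold, but it gives no information on their limits. Our goal in this paper is to control these limits for compact complex parallelizable manifolds. By \cite{Wang}, these are the quotients $X=\Gamma\backslash G$ of a simply connected complex Lie group by a cocompact discrete subgroup.

Recall that $X'$ is a \emph{deformation in the large} of $X$ if the two manifolds are joined by a finite chain of holomorphic families over irreducible bases. We say that $X$ is \emph{rigid in the large} if every such $X'$ is biholomorphic to $X$. Determining the deformations in the large of a given manifold is a classical problem, for which no general method is available (see the introduction of \cite{Rol}). It was solved for projective spaces by Siu \cite{Siu89}, and for complex tori by Catanese \cite{Cat02,Cat04}. Rollenske \cite{Rol} solved it for several classes of complex nilmanifolds.

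\vskip.1cm

We summarize what is known when $G$ is not solvable.

On the one hand, the local theory is well developed. Raghunathan \cite{Rag} proved that $\Gamma\backslash G$ is infinitesimally rigid when $G$ is semisimple without factors $\SL$. Winkelmann \cite{Win} showed that an arbitrary compact complex parallelizable manifold is locally rigid exactly when $b_1(X)=0$. For $G=\SL$, Ghys \cite{Ghys} proved that the small deformations of $\Gamma\backslash G$ are the quotients $X_\rho$ of $G$ by the actions $g\mapsto\gamma g\rho(\gamma)^{-1}$, where $\rho\colon\Gamma\to G$ is a homomorphism close to the trivial one. Jamin \cite{Jam} studied the corresponding part of the Teichm\"uller stack.

On the other hand, Tholozan \cite{Tho} proved that a limit of the locally homogeneous structures of the manifolds $X_\rho$ is still complete. This assumes that the developing maps converge. When only the complex structures converge, the developing maps could a priori diverge, and there is no K\"ahler metric with which to control them. To our knowledge, it was not known whether $\Gamma\backslash G$ can jump to another manifold, even for a simple group $G$.

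\vskip.1cm

Our approach has a point in common with the work of Latorre and Ugarte \cite{LU}. They consider the obstruction to astheno-K\"ahler metrics given by a $\partial\db$-exact form with a sign \cite{ST}. They observe that it is enough to find such a form on a quotient of the Lie algebra, because it pulls back to every extension. We use a related obstruction on the simple quotients of $G$, and we pull back along harmonic maps as well as holomorphic ones. If the developing maps diverged, then the limit would fibre over a projective manifold that carries the obstruction, and this is impossible. For $\SL$ we also pull back, in the spirit of \cite{LU}, a second form with a sign, of top degree, from the cone of singular matrices.

\vskip.1cm

In Section~\ref{sec:obs} we put the obstruction in a homotopy invariant form. The analytic identity behind it is due to Siu \cite{Siu80} and Sampson \cite{Sam}, and Jost and Yau \cite{JY} introduced astheno-K\"ahler metrics in order to use it. Its consequence for the Borel class is due to Reznikov \cite{Rez}; see also \cite{CT}. We claim no novelty for the results of that section.

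In Section~\ref{sec:maps} we study equivariant holomorphic maps defined on the universal cover of an arbitrary compact complex manifold. Theorem~\ref{tangency} shows that the obstruction forces their images to contain pieces of orbits. It is a statement of Ax--Schanuel type (compare \cite{BCFN}). Its proof combines jets with the algebraic reduction, as Dumitrescu \cite{Dum} does for geometric structures. In Proposition~\ref{growth} we deduce a bound on the number of such maps by adapting Siegel's method \cite{Sie}.

Section~\ref{sec:limits} contains our first main result, Theorem~\ref{main-1}: if $X$ has no non-zero closed holomorphic $1$-form, then a limit of copies of $X$ is biholomorphic to $X$. As an application, we prove in Theorem~\ref{rigid} that a compact complex parallelizable manifold is rigid in the large if and only if $b_1=0$. This covers all compact quotients of semisimple groups without factors $\SL$. Example~\ref{jump} shows that the hypothesis on $1$-forms cannot be removed.

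In Section~\ref{sec:SL2} we turn to $G=\SL$. Theorem~\ref{main-2} states that a limit of manifolds $X_\rho$ is again of this form. In Theorem~\ref{families} we conclude that every fibre of an irreducible family containing $\Gamma\backslash G$ is some $X_\rho$, which is a global version of Ghys's theorem. For chains of several families our answer is complete only when $b_1=0$; see Remark-Question~\ref{open}.

\section{An obstruction carried by simple quotients}\label{sec:obs}

\noindent
In this section we fix the notation and describe the obstruction. All manifolds are connected, and $\wt X$ is the universal cover of $X$. Given a homomorphism $\sigma\colon\pi_1(X)\to L$, a map $\Phi$ from $\wt X$ to an $L$-space is \emph{equivariant} if $\Phi(\gamma x)=\sigma(\gamma)\Phi(x)$. A \emph{simple group} is a connected complex algebraic group with simple Lie algebra. Representations of algebraic groups are rational and finite-dimensional.

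Let $X=\Gamma\backslash G$ be compact, with $G$ a simply connected complex Lie group. The holomorphic $1$-forms on $X$ are the left-invariant ones. Hence $X$ has no non-zero closed holomorphic $1$-form if and only if $\frg=[\frg,\frg]$, and in this case we call $G$ \emph{perfect}.

\begin{lemma}\label{dense}
If $G$ is perfect, then it is a linear algebraic group and $\Gamma$ is Zariski dense in $G$.
\end{lemma}

\begin{proof}
The radical of a perfect Lie algebra is nilpotent. So $G$ is the semidirect product of a semisimple group and a unipotent group, and it is algebraic. Let $H$ be the Zariski closure of $\Gamma$. Then $G/H$ is a quotient of $G/\Gamma$, so it is compact and has an invariant probability measure. The first property makes it a flag manifold, and the second one forces this flag manifold to be a point.
\end{proof}

A Hermitian metric $F$ on an $m$-dimensional complex manifold is \emph{astheno-K\"ahler} (AK) if $\partial\db F^{m-2}=0$. Let $S$ be a simple group and let $\{\theta^a\}$ be a basis of left-invariant holomorphic $1$-forms on $S$. Then
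\begin{equation}\label{model}
i\partial\db\Big(\sum_a i\,\theta^a\wedge\bar\theta^a\Big)=\sum_a d\theta^a\wedge d\bar\theta^a\neq 0 .
\end{equation}
By Stokes' theorem, this rules out AK metrics on the compact quotients of $S$. As in \cite[Proposition 3.2]{LU}, it also rules them out on $\Gamma\backslash G$ whenever $G$ is an extension of $S$. We need a version of this fact that depends only on the fundamental group.

Let $K\subset S$ be a maximal compact subgroup. Regard $\frs$ as a real Lie algebra with complex structure $I$, and write $\frs=\frk\oplus\frp$ with $\frp=I\frk$. The Killing form $\langle\,,\rangle$ is negative definite on $\frk$ and positive definite on $\frp$. The formula
$$
\beta(x,y,z)=\langle Ix,[y,z]\rangle,\qquad x,y,z\in\frp,
$$
defines a non-zero invariant $3$-form on $S/K$. It is closed, like every invariant form on a symmetric space.

\begin{definition}
Let $Y$ be a manifold and $\sigma\colon\pi_1(Y)\to S$ a homomorphism. The \textbf{Borel class} of $\sigma$ is $\beta(\sigma)=[u^*\beta]\in H^3(Y,\R)$, where $u\colon\wt Y\to S/K$ is any smooth equivariant map.
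\end{definition}

Since $S/K$ is contractible, $u$ exists and is unique up to equivariant homotopy. Thus $\beta(\sigma)$ is well defined and commutes with pull-backs.

Suppose now that $Y$ is complex. Write $du=\varphi+\bar\varphi$, where $\varphi$ has type $(1,0)$ and takes values in $u^*T(S/K)\otimes\C$. Let $\nabla'+\nabla''$ be the covariant exterior derivative. The equation $(\nabla'+\nabla'')du=0$ gives
$$
\nabla'\varphi=0,\qquad \nabla''\bar\varphi=0,\qquad \nabla''\varphi=-\nabla'\bar\varphi=i\eta,
$$
where $\eta$ is a real $(1,1)$-form with values in the bundle associated to $\frp$. The real $(1,1)$-form $\alpha_u=i\langle\varphi\wedge\bar\varphi\rangle$ descends to $Y$, and it replaces the $2$-form in \eqref{model}.

\begin{lemma}\label{AK}
Let $F$ be an AK metric on a compact complex manifold $Y$ of dimension $m\geq2$. If $\eta\wedge F^{m-1}=0$, then $u^*\beta=0$.
\end{lemma}

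\begin{proof}
Put $\kappa=[\varphi,\varphi]$, a $(2,0)$-form with values in the bundle associated to $\frk\otimes\C$. The curvature is $-\frac12[du,du]$. By the Jacobi identity,
$$
\nabla'\nabla''\varphi=-[[\varphi,\bar\varphi],\varphi]=\tfrac12[\kappa,\bar\varphi].
$$
Hence $\partial\db\langle\varphi\wedge\bar\varphi\rangle=\frac12\langle\kappa\wedge\bar\kappa\rangle+\langle\eta\wedge\eta\rangle$. In orthonormal frames this reads
$$
i\partial\db\alpha_u=\frac12\sum_a\kappa^a\wedge\bar\kappa^a-\sum_b\eta^b\wedge\eta^b .
$$
Each $\eta^b$ is primitive, so $-\eta^b\wedge\eta^b\wedge F^{m-2}\geq0$. Moreover $\kappa^a\wedge\bar\kappa^a\wedge F^{m-2}\geq0$, with equality only where $\kappa^a=0$. Since $\int_Y i\partial\db\alpha_u\wedge F^{m-2}=0$, we get $\kappa=0$.

Thus $du(T^{1,0}Y)$ and $du(T^{0,1}Y)$ are abelian subspaces. Among three tangent vectors of pure type, two have the same type, so $u^*\beta$ vanishes on them.
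\end{proof}

\begin{proposition}\label{vanishing}
If $Y$ is a compact K\"ahler manifold and $\sigma\colon\pi_1(Y)\to S$ has Zariski dense image, then $\beta(\sigma)=0$.
\end{proposition}

\begin{proof}
We may assume $\dim_\C Y\geq2$. The image of $\sigma$ lies in no proper parabolic subgroup, so Corlette's theorem \cite{Cor} provides an equivariant harmonic map $u$. For a K\"ahler metric $F$, harmonicity means $\eta\wedge F^{m-1}=0$, and Lemma~\ref{AK} applies.
\end{proof}

The next result shows that the Borel class is non-zero on every extension of a simple group.

\begin{proposition}\label{nonvanishing}
Let $X=\Gamma\backslash G$ be a compact complex parallelizable manifold, and let $q\colon G\to S$ be a holomorphic homomorphism onto a simple group. Then $\beta(q|_\Gamma)\neq0$ in $H^3(X,\R)$.
\end{proposition}

\begin{proof}
Take for $u$ the composition $G\to S\to S/K$, so that $u^*\beta$ is left-invariant. If it is exact on $X$, averaging over $X$ gives a left-invariant primitive. By the Levi decomposition, $dq\colon\frg\to\frs$ has a section which is a Lie algebra homomorphism. Hence $\beta$ is exact in the complex of left-invariant forms on $S$.

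Let $*\beta$ be the Hodge dual of $\beta$ on $S/K$, and let $\Omega$ be an invariant holomorphic volume form on $S$. Both forms are closed, and $\Omega$ restricts to a non-zero top form on $\frk$. Therefore $\beta\wedge *\beta\wedge\Omega$ is a non-zero exact element of top degree in that complex. This contradicts the unimodularity of $\frs$.
\end{proof}

\section{The structure of equivariant holomorphic maps}\label{sec:maps}

\noindent
In this section $X$ is an arbitrary compact complex manifold. Let $L$ be a linear algebraic group, $V$ a representation of $L$, and $\sigma\colon\pi_1(X)\to L$ a homomorphism with Zariski dense image. Consider an equivariant holomorphic map $\Phi\colon\wt X\to V$.

Let $r$ be the maximal rank of $d\Phi$. It is attained on the complement $U$ of a proper analytic subset. For $x\in U$, the image of a small neighbourhood of $x$ is a germ $Z_x$ of $r$-dimensional submanifold of $V$. We define
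$$
\frh=\{a\in\frl\ \mid\ a\,\Phi(x)\in\im d\Phi_x\ \text{ for every }x\in U\}.
$$
This subspace is invariant under $\sigma(\pi_1(X))$, hence under $L$. So it is an ideal of $\frl$.

\begin{theorem}\label{tangency}
Let $q\colon L\to S$ be an algebraic homomorphism onto a simple group such that $\beta(q\sigma)\neq0$ in $H^3(X,\R)$. Then $dq(\frh)=\frs$.
\end{theorem}

\begin{proof}
If $r=0$ or $r=\dim V$, then $\frh=\frl$ and there is nothing to prove. Since $dq(\frh)$ is an ideal of $\frs$, we suppose that $dq(\frh)=0$ and look for a contradiction. Passing to a finite unramified cover of $X$ changes neither $\frh$ nor the non-vanishing of the Borel class. We may therefore assume that $L$ is connected and, by Selberg's lemma, that $q\sigma(\pi_1(X))$ is torsion-free.

\smallskip
\emph{Step 1: jets.} Let $\mathcal J^m$ be the algebraic variety of $m$-jets of $r$-dimensional submanifolds of $V$. The $m$-jet of $Z_x$ defines an equivariant holomorphic map $\phi_m\colon U\to\mathcal J^m$. Put
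$$
\frh_m(x)=\{a\in\frl\ \mid\ a\cdot\phi_m(x)\in\im(d\phi_m)_x\}.
$$
Choose linear coordinates $(z,w)$ on $V$ in which $Z_x$ is a graph $w=h(z)$. Write the vector field $y\mapsto ay$ as $\sum A^i\partial_{z^i}+\sum B^\lambda\partial_{w^\lambda}$, and let $Q_a=B-\sum A^i\partial_ih$, viewed as a function on $Z_x$. By the prolongation formula \cite[Section 2.3]{Olv}, the vector $a\cdot\phi_m(x)$ is congruent to $\sum_{|\nu|\leq m}\partial^\nu Q_a\,\partial_{w_\nu}$ modulo $\im(d\phi_m)_x$. Thus $a\in\frh_m(x)$ if and only if the $m$-jet of $Q_a$ at $\Phi(x)$ is zero.

By the identity principle, the spaces $\frh_m(x)$ decrease to $\frh$ for every $x\in U$. We fix $m$ such that $\frh_m(x)=\frh$ at some point. This equality then holds on an invariant set $U_1$, which is the complement of a proper analytic subset of $U$.

\smallskip
\emph{Step 2: a projective quotient.} The Zariski closure $W$ of $\phi_m(U)$ is an irreducible $L$-variety. By Rosenlicht's theorem \cite{Ros}, there are an invariant dense open set $W_0\subset W$ and finitely many invariant regular functions $f_i$ on $W_0$ whose common level sets are the orbits.

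The jet coordinates of $\phi_m$ are rational expressions in the derivatives of $\Phi$. So the functions $f_i\circ\phi_m$ are meromorphic on $\wt X$, and they descend to $X$. Take an algebraic reduction of $X$ \cite{Ueno}. It consists of a smooth modification $\mu\colon X'\to X$ and a holomorphic surjection $f\colon X'\to Y$ with connected fibres onto a projective manifold, such that every meromorphic function on $X$ comes from $Y$. We identify $\pi_1(X')$ with $\pi_1(X)$. Let $Y_0\subset Y$ be the set of regular values of $f$.

\smallskip
\emph{Step 3: $q\sigma$ is trivial on a general fibre.} Choose $x\in U_1\cap\phi_m^{-1}(W_0)$ over the locus where $\mu$ is an isomorphism. We also require its image in $Y$ to lie in $Y_0$, off the polar sets of the functions induced by the $f_i$.

Let $P$ be the corresponding fibre of $f$. Let $P_0\subset P$ be the part where $\mu$ is an isomorphism and which is covered by $U_1\cap\phi_m^{-1}(W_0)$. It is obtained from $P$ by removing proper analytic subsets in succession. Hence it is connected and $\pi_1(P_0)\to\pi_1(P)$ is onto. Let $\widehat P_0$ be the component through $x$ of its preimage in $\wt X$.

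The functions $f_i\circ\phi_m$ are constant on $\widehat P_0$, so $\phi_m$ maps $\widehat P_0$ into the orbit of $y=\phi_m(x)$. The Lie algebra of the stabilizer $L_y$ lies in $\frh_m(x)=\frh$. Therefore $\Lambda=q(L_y)$ is finite, and we obtain a holomorphic map
$$
\psi\colon\widehat P_0\longrightarrow L/L_y\longrightarrow S/\Lambda .
$$
If $v$ is tangent to $\widehat P_0$ at $x'$, then $d\phi_m(v)=a\cdot\phi_m(x')$ for some $a\in\frl$. This means that $a\in\frh_m(x')=\frh$, so $d\psi(v)=dq(a)\cdot\psi(x')=0$. Thus $\psi$ is constant. By equivariance, $q\sigma$ maps $\pi_1(P_0)$ into $\Lambda$. Its image is torsion-free, so $q\sigma$ is trivial on $\pi_1(P)$.

\smallskip
\emph{Step 4: descent to $Y$.} Over $Y_0$ the map $f$ is a fibre bundle with connected fibres, and $\pi_1(f^{-1}(Y_0))\to\pi_1(X')$ is onto. Hence $q\sigma$ induces a homomorphism $\sigma_Y\colon\pi_1(Y_0)\to S$ with the same image.

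Let $E$ be a component of $Y\setminus Y_0$ of codimension one, and let $E'$ be a component of $f^{-1}(E)$ that dominates it. Take a small disc transverse to $E'$ at a general point. Its boundary is trivial in $\pi_1(X')$, and $f$ maps it to a positive power of a meridian of $E$. So $\sigma_Y$ sends this meridian to an element of finite order, which must be trivial. It follows that $\sigma_Y$ factors through $\pi_1(Y)$, and $q\sigma=\sigma_Y\circ f_*$.

Proposition~\ref{vanishing} now gives $\mu^*\beta(q\sigma)=f^*\beta(\sigma_Y)=0$. Since $\mu$ has degree one, $\mu^*$ is injective, and this contradicts the hypothesis.
\end{proof}

In the rest of this section, $G$ is a perfect simply connected group of dimension $n$, and $\sigma\colon\pi_1(X)\to G$ satisfies the following condition:
\begin{equation}\label{star}
\begin{array}{l}
\text{the image of $\sigma$ is Zariski dense, and $\beta(q\sigma)\neq0$}\\
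\text{for every homomorphism $q$ of $G$ onto a simple group.}
\end{array}
\end{equation}

\begin{corollary}\label{perfect}
Under \eqref{star}, every equivariant holomorphic map from $\wt X$ to a representation of $G$ has $\frh=\frg$.
\end{corollary}

\begin{proof}
By Theorem~\ref{tangency}, the Lie algebra $\frg/\frh$ has no simple quotient. It is therefore solvable as well as perfect, so it is zero.
\end{proof}

Fix an embedding of $G$ as a closed subgroup of some $\mathrm{SL}(N,\C)$. Let $\mathcal P_m$ be the space of restrictions to $G$ of the polynomials of degree at most $m$ in the matrix entries. The group $G$ acts on it by $(gp)(h)=p(hg)$. Since $\dim\mathcal P_m$ is the Hilbert function of $G$, there is $c>0$ such that
\begin{equation}\label{hilbert}
\dim\mathcal P_m\geq c\,m^n .
\end{equation}

\begin{proposition}\label{growth}
Assume \eqref{star}. For each $m\geq1$, let $\mathcal S_m$ be a vector space of equivariant holomorphic maps $\wt X\to\mathcal P_m$. Let $r$ be the largest rank of the maps $(s_1,\ldots,s_p)$, where $p$ is arbitrary and $s_i\in\bigcup_m\mathcal S_m$. Then $\dim\mathcal S_m=O(m^r)$.
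\end{proposition}

\begin{proof}
Fix a map $\Phi=(s_1,\ldots,s_p)$ of rank $r$, and let $s\in\mathcal S_m$. The map $(\Phi,s)$ also has rank $r$ on $U$. So near each $x\in U$ we can write $s=\hat s\circ\Phi$, with $\hat s$ holomorphic on $Z_x$. Corollary~\ref{perfect}, applied to $(\Phi,s)$, shows that $\frg$ is tangent to $Z_x$ and that
\begin{equation}\label{infinitesimal}
d\hat s_t(at)=a\,\hat s(t),\qquad a\in\frg,\ t\in Z_x .
\end{equation}
Integrating, we get $\hat s(gt)=g\hat s(t)$ for $g$ near $1$ and $t$ near $\Phi(x)$.

Let $e$ be the largest dimension of $\frg\Phi(x)$, and let $U'\subset U$ be the dense open set where it is attained. Fix $x\in U'$ and put $y=\Phi(x)$. We first count the conditions for $s$ to vanish to order $\nu$ at $x$.

Choose a submanifold $T\subset Z_x$ through $y$, of dimension $r-e$ and transverse to $\frg y$. The map $(g,t)\mapsto gt$ from $G\times T$ to $Z_x$ is a submersion at $(1,y)$. Hence $s$ vanishes to order $\nu$ at $x$ as soon as $\hat s|_T$ does so at $y$.

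The isotropy algebras $\frg_t$ form a holomorphic vector bundle over $T$, and $\frg_t\,\hat s(t)=0$ by \eqref{infinitesimal}. Taking terms of lowest order, we see that the first non-zero homogeneous part of $\hat s|_T$ has its coefficients in the space $\mathcal P_m^{\frg_y}$ of invariants. Therefore the maps $s$ vanishing to order $\nu$ at $x$ form a subspace of $\mathcal S_m$ of codimension at most
$$
\nu^{\,r-e}\dim\mathcal P_m^{\frg_y}.
$$
Take an irreducible subvariety $C\subset G$ of dimension $e$ which is smooth at $1$ and transverse there to $\frg_y$. The set $C\exp(\frg_y)$ contains a neighbourhood of $1$, so restriction to $C$ is injective on $\mathcal P_m^{\frg_y}$. Thus $\dim\mathcal P_m^{\frg_y}=O(m^e)$.

Now choose finitely many relatively compact coordinate balls $B_i\subset\wt X$, centred at points $x_i\in U'$, such that the concentric balls $B_i'$ of half the radius project onto $X$. All the $B_i$ are covered by the translates $\gamma B_l'$ with $\gamma$ in one finite set.

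Give $\mathcal P_m$ the quotient of the supremum norm on the unit ball of the space of matrices. There is $A>1$, independent of $m$, such that these elements $\gamma$ act on $\mathcal P_m$ with norm at most $A^m$. Suppose that $s$ vanishes to order $\nu$ at every $x_i$, and put $\|s\|=\max_i\sup_{B_i'}|s|$. The Schwarz lemma gives
$$
\|s\|\leq2^{-\nu}\max_i\sup_{B_i}|s|\leq2^{-\nu}A^m\|s\| .
$$
So $s=0$ when $\nu>m\log_2A$. Taking the least such $\nu$, we conclude that $\dim\mathcal S_m=O(m^{r-e}m^e)$.
\end{proof}

\section{Limits of parallelizable manifolds}\label{sec:limits}

\noindent
In this section and the next one, $M$ is a compact manifold of real dimension $2n$, and $J_k$ is a sequence of complex structures on $M$ converging to $J$ in the $C^\infty$ topology. We pass to subsequences without changing the notation.

The Cauchy--Riemann operators of the $J_k$ satisfy uniform elliptic estimates. Consider a sequence of $J_k$-holomorphic functions, vector fields or forms on $\wt M$ which is locally bounded in $L^2$. It then has a subsequence converging in $C^\infty_{\rm loc}$ to a $J$-holomorphic limit. The same holds on $M$, with coefficients in a fixed flat bundle.

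Suppose that $\pi_1(M)$ is identified with a subgroup $\Gamma$ of an $n$-dimensional linear algebraic group $G$. Let $D_k\colon(\wt M,J_k)\to G$ be biholomorphisms such that
\begin{equation}\label{developing}
D_k(\gamma x)=\gamma\,D_k(x)\,\rho_k(\gamma)^{-1}
\end{equation}
for some homomorphisms $\rho_k\colon\Gamma\to G$. For $a\in\frg$, define a $J_k$-holomorphic vector field $\xi_k(a)$ on $\wt M$ by
$$
dD_k(\xi_k(a))=aD_k .
$$
Then $\gamma_*\xi_k(a)=\xi_k(\Ad(\gamma)a)$. So $\xi_k$ is a holomorphic vector field on $(M,J_k)$ with coefficients in a flat bundle that does not depend on $k$. Note that $\xi_k$ is unchanged if $D_k$ is multiplied on the right by an element of $G$.

\begin{lemma}\label{fields}
Let $V$ be a representation of $G$ and let $v_k\in V$. Suppose that the maps $D_kv_k$ converge to a map $\Phi$ which has rank $n$ at some point. Then a subsequence of $\xi_k$ converges to a limit $\xi$, and $d\Phi(\xi(a))=a\Phi$ for all $a\in\frg$.
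\end{lemma}

\begin{proof}
We have $d(D_kv_k)(\xi_k(a))=aD_kv_k$, so it suffices to bound $\xi_k$ in $L^2$. If $\|\xi_k\|\to\infty$, then a subsequence of $\xi_k/\|\xi_k\|$ converges to some $\zeta\neq0$, and $d\Phi(\zeta(a))=0$ for all $a$. But $d\Phi$ is injective on a dense set, a contradiction.
\end{proof}

\begin{theorem}\label{main-1}
Let $X=\Gamma\backslash G$ be a compact complex parallelizable manifold with no non-zero closed holomorphic $1$-form. Suppose that there are biholomorphisms $(M,J_k)\to X$ which all induce the same isomorphism $\pi_1(M)\cong\Gamma$. Then $(M,J)$ is biholomorphic to $X$, by a map inducing that isomorphism.
\end{theorem}

\begin{proof}
The biholomorphisms lift to maps $D_k$ as in \eqref{developing}, with $\rho_k$ trivial. Condition \eqref{star} is topological. By Lemma~\ref{dense} and Proposition~\ref{nonvanishing}, it holds for $(M,J)$ and the inclusion $\Gamma\subset G$.

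For each $m$, the maps $D_kp$ with $p\in\mathcal P_m$ form a space of $J_k$-holomorphic sections of a fixed flat bundle on $M$. This space has dimension $\dim\mathcal P_m$. Choose an $L^2$-orthonormal basis of it. By a diagonal argument, we may assume that these bases converge for every $m$. Their limits span spaces $\mathcal S_m$ of equivariant $J$-holomorphic maps $\wt M\to\mathcal P_m$, with $\dim\mathcal S_m=\dim\mathcal P_m$.

By \eqref{hilbert} and Proposition~\ref{growth}, finitely many of these limits form a map $\Phi$ of rank $n$. Hence Lemma~\ref{fields} applies, and we may assume that $\xi_k\to\xi$.

Let $\Omega$ be a bi-invariant holomorphic volume form on $G$, and let $a_1,\ldots,a_n$ be a basis of $\frg$ with $\Omega(a_1,\ldots,a_n)=1$. The forms $\Omega_k=D_k^*\Omega$ descend to $M$. The number $\big|\int_M\Omega_k\wedge\overline\Omega_k\big|$ is the volume of $X$, so it does not depend on $k$. Thus $\Omega_k$ is bounded in $L^2$, and we may assume that it converges. Passing to the limit in
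$$
\Omega_k(\xi_k(a_1),\ldots,\xi_k(a_n))=1,
$$
we see that $\xi$ is an isomorphism from $\frg$ onto the holomorphic tangent space at every point of $\wt M$. Consequently, the inverses $\xi_k^{-1}=dD_k\,D_k^{-1}$ converge to $\xi^{-1}$.

Normalize $D_k(x_0)=1$ at a base point by a right translation. Integrating the linear equations $dD_k=\xi_k^{-1}D_k$ along paths, we find that $D_k$ converges to an equivariant local biholomorphism $D\colon(\wt M,J)\to G$. The induced map $(M,J)\to X$ is a covering, because $M$ is compact. It is an isomorphism on fundamental groups, so it is a biholomorphism.
\end{proof}

\begin{corollary}\label{no-jump}
Let $X$ be as in Theorem~\ref{main-1}. If a holomorphic family of compact complex manifolds over the disc has $X_t\cong X$ for all $t\neq0$, then $X_0\cong X$.
\end{corollary}

\begin{proof}
Trivialize the family differentiably. By the theorem of Fischer and Grauert \cite{FG}, it is holomorphically locally trivial over the punctured disc. Along a ray to the origin we can therefore choose biholomorphisms $X_t\to X$ inducing a constant isomorphism of fundamental groups. Now apply Theorem~\ref{main-1}.
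\end{proof}

\subsection{An application to rigidity in the large}

We use the following two results of Winkelmann \cite{Win} on a compact complex parallelizable manifold $X$. If $b_1(X)=0$, then $H^1(X,T_X)=0$. If $b_1(X)>0$, then there is a family over the disc with $X_0\cong X$ and $X_t\not\cong X$ for $t\neq0$.

\begin{theorem}\label{rigid}
A compact complex parallelizable manifold $X$ is rigid in the large \textbf{if and only if} $b_1(X)=0$.
\end{theorem}

\begin{proof}
The condition is necessary by the second result above. Conversely, let $b_1(X)=0$. A closed holomorphic $1$-form on $X$ is then exact, hence zero.

Any two points of an irreducible complex space are joined by a chain of holomorphic discs. So it suffices to consider a family $(M,J_t)$ over a disc, with one fibre biholomorphic to $X$. That fibre gives an isomorphism $\pi_1(M)\cong\Gamma$. Let $T_0$ be the set of parameters $t$ for which some biholomorphism $(M,J_t)\to X$ induces it.

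Since $H^1(X,T_X)=0$, the family is holomorphically trivial near each point of $T_0$, so $T_0$ is open. It is closed by Theorem~\ref{main-1}. Hence $T_0$ is the whole disc.
\end{proof}

Suppose that $G$ is semisimple without factors $\SL$. Then its lattices have Kazhdan's property (T), so $b_1=0$, and all compact quotients of $G$ are rigid in the large. The next example shows that a single closed holomorphic $1$-form can destroy the conclusion of Corollary~\ref{no-jump}.

\begin{example}\label{jump}
Let $\Gamma$ be a cocompact lattice in $G=\SL$, and let $p\colon E\to\mathbb P^1$ be a double cover by an elliptic curve. Multiplying a non-zero extension class by $t\in\C$, we obtain a family of bundles
$$
0\to\mathcal O(-1)\to\mathcal V_t\to\mathcal O(1)\to0
$$
on $\mathbb P^1$. Here $\mathcal V_t$ is trivial for $t\neq0$, and $\mathcal V_0=\mathcal O(-1)\oplus\mathcal O(1)$.

Let $Q_t\to E$ be the principal $G$-bundle of unimodular frames of $p^*\mathcal V_t$, with $G$ acting on the left, and put $X_t=\Gamma\backslash Q_t$. For $t\neq0$ we have $X_t\cong(\Gamma\backslash G)\times E$, a parallelizable fourfold. The sections of
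$$
\operatorname{ad}Q_0=p^*\mathcal O(2)\oplus\mathcal O\oplus p^*\mathcal O(-2)
$$
give five linearly independent holomorphic vector fields on $X_0$. Hence $X_0$ is not parallelizable.
\end{example}

\section{On the deformations of compact quotients of $\SL$}\label{sec:SL2}

\noindent
In this section $G=\SL$, and $\Gamma\subset G$ is a torsion-free cocompact lattice. We write $N=\Gamma\backslash\mathbb H^3$. A homomorphism $\rho\colon\Gamma\to G$ is \emph{admissible} if the action $g\mapsto\gamma g\rho(\gamma)^{-1}$ on $G$ is free, properly discontinuous and cocompact. We denote the quotient by $X_\rho$ and call it a \emph{Ghys manifold}. The following results will be needed.

\begin{itemize}
\item[(a)] Every sufficiently small deformation of $\Gamma\backslash G$ is a Ghys manifold \cite{Ghys}.
\item[(b)] The admissible homomorphisms form an open subset of $\operatorname{Hom}(\Gamma,G)$ \cite{GK}.
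\item[(c)] If a discrete subgroup of $G\times G$ acts properly discontinuously and cocompactly on a non-empty connected open subset of $G$, then this subset is $G$ \cite{Tho}.
\end{itemize}

The first part of the next lemma goes back to Kassel \cite{Kas}. We include a proof for convenience.

\begin{lemma}\label{admissible}
Let $\rho$ be admissible.
\begin{itemize}
\item[\textit{(i)}] For every $\gamma\in\Gamma$, the number $|\tr\rho(\gamma)|$ is bounded by a constant that depends only on $\gamma$.
\item[\textit{(ii)}] The Borel class of the inclusion $\Gamma\subset G$ is non-zero in $H^3(X_\rho,\R)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $o\in\mathbb H^3$ be the point fixed by $\mathrm{SU}(2)$. Put $\mu(g)=d(o,go)$ and $\delta(\gamma)=\mu(\gamma)-\mu(\rho(\gamma))$. By the Cartan decomposition, for each $\gamma$ there is $h\in\mathrm{SU}(2)$ with $\mu(\gamma h\rho(\gamma)^{-1})=|\delta(\gamma)|$. The action is proper, so $|\delta(\gamma)|\to\infty$ as $\gamma$ leaves finite sets. The function $\delta$ has bounded increments on a Cayley graph, and $\Gamma$ has one end. Hence $\delta\to+\infty$ or $\delta\to-\infty$.

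In the second case $\rho$ is injective with discrete image. Then $\rho(\Gamma)\backslash\mathbb H^3$ is homotopy equivalent to $N$, so it is compact. Mostow rigidity implies that $\delta$ is bounded, a contradiction. Thus $\delta\to+\infty$. Applying this to the powers of $\gamma$, we see that the translation length of $\rho(\gamma)$ is at most that of $\gamma$. This proves (i).

For (ii), the classifying map $X_\rho\to N$ has homotopy fibre $G\simeq S^3$. A bi-invariant holomorphic volume form on $G$ generates $H^3(G,\C)$ and descends to $X_\rho$. By the Leray--Hirsch theorem, $H^3(N,\R)$ injects into $H^3(X_\rho,\R)$. Finally, $\beta$ is a non-zero multiple of the volume form of $\mathbb H^3$.
\end{proof}

We now pull back an obstruction from the cone of singular matrices. It is the top degree case of the obstructions in \cite[Remark 3.3]{LU}.

\begin{lemma}\label{cone}
Let $X$ be a compact complex threefold, and let $\rho,\rho'\colon\pi_1(X)\to G$ be homomorphisms. Let $\Delta\colon\wt X\to M_2(\C)$ be a holomorphic map with $\det\Delta=0$ and $\Delta(\gamma x)=\rho'(\gamma)\Delta(x)\rho(\gamma)^{-1}$. Then $d\Delta$ has rank at most $2$ everywhere.
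\end{lemma}

\begin{proof}
We may assume $\Delta\not\equiv0$. The local rings of $\wt X$ are factorial, so locally $\Delta$ is the product of a holomorphic column $(p_1,p_2)^{T}$ and a holomorphic row $(r_1,r_2)$. Two such factorizations differ by $(p,r)\mapsto(fp,f^{-1}r)$, with $f$ meromorphic. Hence
$$
\tau=(p_1dp_2-p_2dp_1)\wedge(r_1dr_2-r_2dr_1)
$$
is a globally defined holomorphic $2$-form. It is invariant under $\pi_1(X)$, so it descends to $X$. The form $i\,d\tau\wedge d\bar\tau$ is exact and non-negative, and therefore $d\tau=0$.

On a dense open subset of the cone $\{\det=0\}$ we have coordinates $(s,y,z)$, given by $p=(s,sy)^T$ and $r=(1,z)$. In them, $d\tau$ is the pull-back of $2s\,ds\wedge dy\wedge dz$. This would be non-zero if $d\Delta$ had rank $3$ at some point.
\end{proof}

\begin{theorem}\label{main-2}
If every $(M,J_k)$ is biholomorphic to a Ghys manifold $X_{\rho_k}$, then $(M,J)$ is biholomorphic to a Ghys manifold.
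\end{theorem}

\begin{proof}
The group $\operatorname{Out}(\Gamma)$ is finite by Mostow rigidity. After passing to a subsequence, we can thus identify $\pi_1(M)$ with $\Gamma$ and lift the biholomorphisms to maps $D_k$ satisfying \eqref{developing}.

\smallskip
\emph{Step 1: a normalized limit.} Let $\gamma_1,\ldots,\gamma_l$ generate $\Gamma$. Let $\Sigma$ be the finite set of products $\gamma_{i_1}\cdots\gamma_{i_p}$ with $i_1<\cdots<i_p$, including the identity. For $g,h\in G$ we have
$$
g+g^{-1}=\tr g,\qquad gh+hg=(\tr g)h+(\tr h)g+\tr(gh)-\tr g\,\tr h .
$$
These identities express each $\rho_k(\gamma)$ as a linear combination of the matrices $\rho_k(w)$, $w\in\Sigma$. The coefficients are universal polynomials in traces, so they are bounded in $k$ by Lemma~\ref{admissible}~(i).

Fix a volume form on $M$ and a compact set $C\subset\wt M$ whose interior projects onto $M$. Define Hermitian norms on $\C^2$ by
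$$
\|v\|_k^2=\sum_{w\in\Sigma}\int_C|D_k\,\rho_k(w)v|^2 .
$$
Expanding $\rho_k(w\gamma)$ as above, we get $\|\rho_k(\gamma)v\|_k\leq c_\gamma\|v\|_k$, with $c_\gamma$ independent of $k$.

Let $g_k\in\mathrm{GL}(2,\C)$ be a matrix whose columns are orthonormal for $\|\cdot\|_k$. Put $\Delta_k=D_kg_k$, and replace $\rho_k$ by $g_k^{-1}\rho_kg_k$, which is still admissible. The homomorphisms $\rho_k$ are now bounded. The maps $\Delta_k$ are bounded in $L^2(C)$, hence locally on $\wt M$ by equivariance. We may assume that $\rho_k\to\rho$ and $\Delta_k\to\Delta$, where $\Delta$ is $J$-holomorphic and
$$
\Delta(\gamma x)=\gamma\Delta(x)\rho(\gamma)^{-1},\qquad\sum_{w\in\Sigma}\int_C|\Delta\,\rho(w)v|^2=|v|^2 .
$$
Since $\Delta(x)\rho(w)v=w\Delta(w^{-1}x)v$, it follows that
\begin{equation}\label{no-kernel}
\Delta v\not\equiv0\qquad\text{for every non-zero }v\in\C^2 .
\end{equation}

\smallskip
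\emph{Step 2: left multiplication is tangent to the image of $\Delta$.} Let $L\subset G\times G$ be the Zariski closure of $\{(\gamma,\rho(\gamma))\mid\gamma\in\Gamma\}$. The first projection $q\colon L\to G$ is onto by Lemma~\ref{dense}. Hence $\frl\cap(\frg\oplus0)$ is an ideal of $\frg\oplus0$.

Suppose that this ideal is zero. Then $\frl$ is the graph of an automorphism $\Ad(c)$ of $\frg$. As $L$ normalizes $\frl$, we get $\Ad\rho(\gamma)=\Ad(c\gamma c^{-1})$ for all $\gamma$. By Weil's local rigidity theorem \cite{Weil}, for large $k$ there is $c_k\in G$ with $\rho_k(\gamma)=\pm c_k\gamma c_k^{-1}$ for all $\gamma$. The orbit of $c_k^{-1}$ is then finite, which contradicts the admissibility of $\rho_k$.

Therefore $\frg\oplus0\subset\frl$. By Lemma~\ref{admissible}~(ii) and Theorem~\ref{tangency}, the ideal $\frh$ associated to $\Delta$ projects onto $\frg$. So it contains $[\frg\oplus0,\frh]=\frg\oplus0$. In other words,
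\begin{equation}\label{left}
\frg\,\Delta(x)\subset\im d\Delta_x\qquad\text{for general }x\in\wt M .
\end{equation}

\smallskip
\emph{Step 3: the limit is invertible.} The function $\det\Delta$ is the limit of the constants $\det g_k$. Suppose that it is zero. At a general point, $\Delta(x)$ is a matrix of rank one and $\frg\Delta(x)$ has dimension $2$. The kernel of the matrix does not change in these two directions. By \eqref{no-kernel}, the map $x\mapsto\ker\Delta(x)\in\mathbb P^1$ is not constant. So \eqref{left} shows that $d\Delta$ has rank $3$ at a general point, contrary to Lemma~\ref{cone}.

\smallskip
\emph{Step 4: conclusion.} Divide $g_k$ by a convergent sequence of square roots of $\det g_k$. We obtain right translates of the $D_k$, still denoted by $D_k$, which converge to a holomorphic map $D\colon\wt M\to G$. By \eqref{left}, $D$ has rank $3$ at a general point. Lemma~\ref{fields} then gives vector fields with $dD(\xi(a))=aD$ everywhere, so $D$ is a local biholomorphism.

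A local diffeomorphism which is a $C^1_{\rm loc}$-limit of injective maps is injective. Thus $\Gamma$ acts freely, properly discontinuously and cocompactly on the open set $D(\wt M)$, through $g\mapsto\gamma g\rho(\gamma)^{-1}$. By (c), this set is $G$. Hence $\rho$ is admissible and $(M,J)\cong X_\rho$.
\end{proof}

\subsection{Irreducible families}

We finally combine Theorem~\ref{main-2} with the local results (a) and (b).

\begin{proposition}\label{disc}
In a holomorphic family of compact complex threefolds over a disc, the set $T_0$ of parameters whose fibre is a Ghys manifold is either closed and discrete, or the whole disc.
\end{proposition}

\begin{proof}
The set $T_0$ is closed by Theorem~\ref{main-2}. It suffices to show that every accumulation point $t_\infty$ of $T_0$ is an interior point. Take $t_k\in T_0\setminus\{t_\infty\}$ converging to $t_\infty$. The proof of Theorem~\ref{main-2} gives an identification $\pi_1(M)=\Gamma$ and a convergent sequence $(t_k,\rho_k,D_k)\to(t_\infty,\rho,D)$.

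Consider all triples $(t,\rho',D')$, where $\rho'\in\operatorname{Hom}(\Gamma,G)$ and $D'\colon(\wt M,J_t)\to M_2(\C)$ is holomorphic with $D'(\gamma x)=\gamma D'(x)\rho'(\gamma)^{-1}$. Such a $D'$ is a section of a vector bundle on $X_t$ which depends holomorphically on $(t,\rho')$. By Grauert's direct image theorem, these triples form a complex space $\mathcal Z$, with the topology of locally uniform convergence.

The holomorphic function $t$ on $\mathcal Z$ is not constant near $(t_\infty,\rho,D)$. So it is non-constant on some local irreducible component, and it maps every neighbourhood of this point onto a neighbourhood of $t_\infty$.

For $(t,\rho',D')$ close to that point, $\rho'$ is admissible by (b). Moreover $\det D'$ is a non-zero constant, and $dD'$ has rank $3$ everywhere. A scalar multiple of $D'$ therefore induces a covering $X_t\to X_{\rho'}$, which is an isomorphism on fundamental groups. Hence $t\in T_0$.
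\end{proof}

\begin{theorem}\label{families}
Consider a holomorphic family of compact complex manifolds over an irreducible complex space. If one fibre is biholomorphic to $\Gamma\backslash\SL$, then every fibre is a Ghys manifold.
\end{theorem}

\begin{proof}
After resolving singularities, we may assume that the base is a connected manifold. Let $T_1$ be the interior of the set of parameters whose fibre is a Ghys manifold. It is non-empty by (a).

Let $B$ be a coordinate ball that meets $T_1$. Every point of $B$ lies on a complex line meeting $T_1\cap B$, and this line cuts $B$ in a disc. Proposition~\ref{disc} then gives $B\subset T_1$. Thus $T_1$ is closed as well as open, so it is the whole base.
\end{proof}

\begin{remark-question}\label{open}
When $b_1(\Gamma)=0$, Theorem~\ref{rigid} determines all the deformations in the large of $\Gamma\backslash\SL$. When $b_1(\Gamma)>0$, a chain of families could still leave the class of Ghys manifolds. By Theorem~\ref{main-2}, this can only happen through a small deformation of some $X_\rho$, with $\rho$ non-trivial. What remains is therefore a local question, which is studied in \cite{Jam} and on which we make no claim here: \emph{is every small deformation of every $X_\rho$ a Ghys manifold?}
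\end{remark-question}

\end{document}
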